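# Asymptotically Optimal Line Packings and Equiangular Lines via Boundary Frames

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Welch bound limits how close to orthogonal $N$ unit vectors in dimension $d$ can be. The constructions known to attain it, exactly or asymptotically, need special parameters. We prove that the bound is attained up to a factor $1+o(1)$ whenever $N-d\to\infty$, provided that $N\le d^2$ in the complex case or $N\le d^{3/2}$ in the real case. For $N=O(d)$ the vectors can be taken real and exactly equiangular. More precisely, the maximum number of equiangular lines in $\mathbb R^d$ with angle $\arccos(1/a)$ is $d+(1+o(1))d^2/(a^2-d)$ when $a$ is odd, $d/a\to\infty$ and $d\le(1-\varepsilon)a^2$. The construction spreads the boundary vectors of a simplex over a graph decomposition and then corrects the angle at a negligible cost in dimension. We also obtain the asymptotics of maximal relative projection constants and of the maximal $k$-th eigenvalue of a graph.

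## 1. Introduction

Packing lines through the origin is a basic problem in coding theory, frame theory and discrete geometry (Conway et al., 1996; Strohmer and Heath, 2003). For $\mathbb F\in\{\mathbb R,\mathbb C\}$ and $N>d$, let $\mu_{\mathbb F}(d,N)$ be the minimum of $\max_{i\ne j}|\langle x_i,x_j\rangle|$ over unit vectors $x_1,\dots,x_N\in\mathbb F^d$. Their Gram matrix has trace $N$ and rank at most $d$, so its squared Frobenius norm is at least $N^2/d$. This gives the bound of Welch (1974),
$$
\mu_{\mathbb F}(d,N)\ge W(d,N):=\sqrt{\frac{N-d}{d(N-1)}}. \tag{1.1}
$$
Let $N_{1/a}(d)$ be the maximum number of lines in $\mathbb R^d$ with common angle $\arccos(1/a)$. The same computation gives the *relative bound* of van Lint and Seidel (1966),
$$
N_{1/a}(d)\le d+\frac{d(d-1)}{a^2-d}\qquad\text{for } d<a^2. \tag{1.2}
$$

Configurations attaining these bounds are called equiangular tight frames. They have been built from conference matrices, difference sets, Steiner systems (Goethals and Seidel, 1970; Fickus et al., 2012) and group divisible designs (Fickus and Jasper, 2019). Fickus and Mixon (2015) give a survey. In the infinite families known to us, the redundancy $N/d$ tends to $1$, to $\infty$, to an integer $m$, or to $m/(m-1)$.

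A second line of work asks only for approximate optimality. Character sums give complex codebooks that approach (1.1) along special sequences of parameters (e.g., Heng et al., 2017). Bryant and Ó Catháin (2015) used pairwise balanced designs and complex Hadamard matrices to treat every rational redundancy, up to a constant factor. Bukh and Cox (2020) studied $d+k$ vectors with $k$ fixed and $d\to\infty$. They obtained exact results for several values of $k$ and estimates of order $\sqrt k/d$ in general.

For equiangular lines, recent progress has mainly concerned upper bounds and dimensions beyond $a^2$ (Balla et al., 2018; Balla, 2021; Ge and Liu, 2026). In particular, Jiang et al. (2021) determined $N_{1/a}(d)$ for each odd $a$ once $d$ is sufficiently large.

To our knowledge, two basic questions have remained open. Is (1.1) asymptotically correct at a general redundancy, such as $N/d\to5/2$? Is (1.2) asymptotically correct for a general odd $a$ and a general dimension below $a^2$?

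We answer both affirmatively. First, we determine the excess $N_{1/a}(d)-d$ up to a factor $1+o(1)$, for every odd $a$ with $d/a\to\infty$ and $d\le(1-\varepsilon)a^2$. Second, we determine $\mu_{\mathbb F}(d,N)$ to the same accuracy in the ranges given in the abstract. For the problem of Bukh and Cox, this gives
$$
\mu_{\mathbb F}(d,d+k)=(1+o(1))\sqrt{\frac{k}{d(d+k)}}\qquad\text{as }k\to\infty,\text{ uniformly in }d\ge k.
$$
Third, we deduce matching asymptotics for projection constants and graph eigenvalues.

Section 2 develops the construction and Section 3 states the main results. Section 4 works out an example, and Section 5 describes what remains open. Quoted theorems and all proofs are in the appendix.

## 2. General methodology

**Notations.** We write $I$, $J$ and $\mathbf 1$ for the identity matrix, the all-ones matrix and the all-ones vector. The relation $x\sim y$ means $x/y\to1$. An integer $h$ is a *Hadamard order* if some $H\in\{\pm1\}^{h\times h}$ satisfies $HH^T=hI$. A *$G$-decomposition* of the complete graph $K_v$ is a partition of its edges into copies of the graph $G$.

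### 2.1 Sign systems

**A motivating example.** Take a design on $v$ points in which every pair of points lies in one block and every point lies in $h$ blocks, where $h$ is a Hadamard order. Use one coordinate per block. For each point, write the rows of a Hadamard matrix in the coordinates of its blocks. This Steiner construction gives $vh$ vectors of squared norm $h$, with inner products in $\{0,\pm1\}$.

The redundancy is the average block size. If all blocks have the same fixed size, the construction approaches (1.1). If we reach redundancy $5/2$ by mixing blocks of sizes $2$ and $3$, it misses (1.1) by the factor $\sqrt{16/15}$. Our remedy is to let each block carry a small frame of fractional redundancy in place of a single coordinate.

**Definition 1.** An *$(a,N,D)$-system* is a family of $N$ vectors in $\mathbb R^D$ with squared norm $a$ and pairwise inner products in $\{0,\pm1\}$. Its *graph* joins the pairs with nonzero inner product. The system is *complete* if this graph is complete. It is *$v$-partite* if the graph is complete $v$-partite with parts of equal size.

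**Remark 1.** For $a>1$, a complete $(a,N,D)$-system exists if and only if $N_{1/a}(D)\ge N$. The vectors need not span $\mathbb R^D$, so in a complete system we may always decrease $N$ or increase $D$.

**Theorem 1.** *The following constructions are available.*

*(a) (Boundary frames.) For integers $1\le j<n$, there is a $\big(j,\binom nj,\binom{n-1}{j-1}\big)$-system whose graph is $j(n-j)$-regular.*

*(b) (Spreading.) Suppose an $(a,N,D)$-system has a $\Delta$-regular graph $G$, with $\Delta\ge1$. Let $h$ be a Hadamard order and $v=\Delta h+1$. If $K_v$ has a $G$-decomposition, there is a $v$-partite $(ah,\,vh,\,vhD/N)$-system.*

*(c) (Product.) A $v$-partite $(a,vm,D)$-system and a $v$-partite $(a',vm',D')$-system give a $v$-partite $(aa',\,vmm',\,DD')$-system.*

*(d) (Filling.) A $v$-partite $(a,vm,D)$-system and a complete $(b,m,D')$-system give a complete $(a+b,\,vm,\,D+vD')$-system.*

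*(e) (Replication.) Suppose there is a complete $(a,N,D)$-system, with $a$ an integer and $D\le N$. Let $t>0$ be even, $b$ odd and $e\ge0$ an integer, with $|b-ta|<t$ and $\sqrt{etN}\le b-t$. Then there is a complete $\big(b,\ tN+e,\ tN+e-(N-D)\big)$-system.*

**Remark 2.** The vectors in (a) are the columns of the classical boundary matrix of a simplex (see Kalai, 1983). Their redundancy $n/j$ can be any rational number above $1$. For $j=1$, part (b) reduces to the Steiner construction. Part (c) follows the tensor products of Fickus and Mayo (2021). Part (d) adapts the filling of holes in design theory; compare Fickus and Jasper (2019). Part (e) refines the Kronecker blow-up used by Nikiforov (2015) and by Bukh and Cox (2020).

### 2.2 Asymptotic existence

**Theorem 2.**

*(a) Let $\gamma=n/j>1$ be rational. For infinitely many $h$ there is, for some $v$, a $v$-partite $(a_0,N_0,D_0)$-system with*
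$$
a_0=jh,\qquad N_0=vh=\gamma D_0,\qquad \frac{N_0}{a_0^2}=\gamma-1+\frac1{j^2h}.
$$

*(b) Fix an integer $K\ge1$. For every sufficiently large odd $b$, there is a complete $(b,Kb^2,2b^2)$-system.*

*(c) Fix $c\in(0,1)$. As $a\to\infty$ through all odd integers, there are complete $(a,N,D)$-systems with*
$$
D\sim ca^2,\qquad N\sim\frac{c}{1-c}\,a^2 .
$$

**Remark 3.** The system in (a) has the right redundancy and nearly the right angle, but some of its pairs are orthogonal and $a_0$ is restricted. The system in (b) need not be optimal, but it exists for every large odd $b$ and has arbitrarily large redundancy. Filling an enlarged copy of the first with the second removes both defects and adds few dimensions. This gives (c).

## 3. Main results

### 3.1 Sharpness of the relative bound

**Theorem 3.** *Fix $\varepsilon>0$. Along every sequence of pairs $(a,d)$ with $a$ odd, $d/a\to\infty$ and $d\le(1-\varepsilon)a^2$,*
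$$
N_{1/a}(d)=d+(1+o(1))\,\frac{d^2}{a^2-d}.
$$

**Remark 4.** Oddness cannot be dropped. By Neumann's theorem (Lemmens and Seidel, 1973), $N_{1/a}(d)>2d$ forces $a$ to be an odd integer. The condition $d/a\to\infty$ says exactly that the excess allowed by (1.2) tends to infinity.

### 3.2 Sharpness of the Welch bound

**Theorem 4.** *Let $N-d\to\infty$. Assume $N\le d^2$ if $\mathbb F=\mathbb C$, and $N\le d^{3/2}$ if $\mathbb F=\mathbb R$. Then*
$$
\mu_{\mathbb F}(d,N)=(1+o(1))\,W(d,N).
$$
*If $N=O(d)$, there is a complete $(a,N,d)$-system with $1/a\sim W(d,N)$.*

**Remark 5.** The complex range is essentially the largest possible. The Welch bound is off by a constant factor when $N-d\ge2$ is fixed (Bukh and Cox, 2020) and when $N\ge(1+\varepsilon)d^2$ (Levenshtein, 1982). The new case of Theorem 4 is $N=O(d)$. For $N/d\to\infty$ we only adjust standard constructions.

### 3.3 Extension to projection constants and graph eigenvalues

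For a subspace $E$ of real $\ell_\infty^N$, consider the least norm of a projection onto $E$. Let $\Pi(k,N)$ be the maximum of this quantity over $k$-dimensional subspaces. Let $\Lambda(k,N)$ be the maximum of the $k$-th largest adjacency eigenvalue over graphs on $N$ vertices. Nikiforov (2015) studied the latter for fixed $k$.

**Theorem 5.** *Fix $\varepsilon>0$. If $k\to\infty$ and $k\le(1-\varepsilon)N$, then*
$$
\Pi(k,N)\sim\sqrt{\frac{k(N-k)}{N}},\qquad \Lambda(k,N)\sim\frac12\sqrt{\frac{N(N-k)}{k}}.
$$

## 4. A worked example

**Example 1 (Redundancy $5/2$).** Take $n=5$ and $j=2$. The boundary frame consists of ten vectors $e_p-e_q$ spanning a $4$-dimensional space, and its graph $G$ is $6$-regular.

Let $h$ be a large Hadamard order divisible by $10$. Then $K_{6h+1}$ has a $G$-decomposition by Lemma 2. Apply Theorem 1(b), and fill with the complete $(1,h,1)$-system consisting of $h$ copies of the number $1$. We obtain equiangular lines with
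$$
a=2h+1,\qquad N=h(6h+1),\qquad d=(6h+1)\Big(\frac{2h}5+1\Big).
$$
The ratio of $N$ to the right side of (1.2) is
$$
\frac{h(2h-3)}{(h+1)(2h+5)}=1-O(d^{-1/2}).
$$

## 5. Conclusion

The Welch bound and the relative bound are asymptotically attained at every bounded redundancy, as soon as the excess $N-d$ tends to infinity. Over $\mathbb C$, the Welch bound is asymptotically attained all the way to $N=d^2$.

We do not settle the real packing problem for $d^{3/2}<N\le d(d+1)/2$, nor the sharpness of (1.2) when $d/a^2\to1$. Our proof also gives no explicit rate for the $o(1)$ terms in Theorems 3–5.

## Appendix

### A. Quoted theorems

**Lemma 1** (Paley, 1933). *If $q\equiv3\pmod4$ is prime, then $q+1$ is a Hadamard order. For every odd prime $q$, the number $2(q+1)$ is a Hadamard order.*

By the prime number theorem, as $x\to\infty$ there are primes $q\le x$ with $q\sim x$. Hence there are also even Hadamard orders $g\sim x$.

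**Lemma 2** (Wilson, 1976). *Let $G$ be a $\Delta$-regular graph with $m\ge1$ edges. For all sufficiently large $v$ with $\Delta\mid v-1$ and $m\mid\binom v2$, the graph $K_v$ has a $G$-decomposition.*

**Lemma 3** (Chowla et al., 1960). *Fix $v\ge2$. For all sufficiently large $g$ there are $v-2$ mutually orthogonal Latin squares of order $g$. Equivalently, a set of $g^2$ points has $v$ partitions into lines of size $g$ such that lines from different partitions meet in exactly one point.*

**Lemma 4** (Vinogradov's theorem with prescribed proportions). *Fix $\theta_1,\theta_2,\theta_3>0$ with sum $1$. As $m\to\infty$ through odd integers, one can write $m=p_1+p_2+p_3$ with primes $p_i\sim\theta_im$.*

This form follows from the complexity-one case of Green and Tao (2010). For convex $\Omega\subset\{x,y>0,\ x+y<m\}$, the von Mangoldt weighted count of triples $(x,y,m-x-y)$ with $(x,y)\in\Omega$ is $\mathfrak S(m)\operatorname{area}(\Omega)+o(m^2)$. The singular series satisfies $\mathfrak S(m)\ge1$ for odd $m$, and proper prime powers contribute $o(m^2)$. Take $\Omega$ to be a square of side $\delta m$ around $(\theta_1m,\theta_2m)$, and let $\delta\to0$ slowly.

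**Lemma 5** (Baker et al., 2001). *The least prime $q\ge d$ satisfies $q-d=O(d^{0.525})$.*

**Lemma 6** (König et al., 1983). *$\Pi(k,N)\le\big(k+\sqrt{k(N-k)(N-1)}\big)/N$.*

### B. Proof of Theorem 1

(a) Take orthonormal vectors $e_B$ indexed by the subsets of $\{1,\dots,n\}$. For $A=\{i_1<\dots<i_r\}$, put
$$
\partial e_A=\sum_{s=1}^r(-1)^{s-1}e_{A\setminus\{i_s\}},
$$
so that $\partial^2=0$. Let $u_A=\partial e_A$ for $|A|=j$. Then $\|u_A\|^2=j$.

Two distinct $j$-sets contain a common $(j-1)$-set exactly when they meet in $j-1$ elements, and that subset is then unique. So the inner products lie in $\{0,\pm1\}$ and the graph is $j(n-j)$-regular.

If $1\notin A$, the identity $\partial^2e_{A\cup\{1\}}=0$ expresses $u_A$ through vectors $u_B$ with $1\in B$. Hence the span has dimension at most $\binom{n-1}{j-1}$.

(b) Each vertex $p$ of $K_v$ lies in $(v-1)/\Delta=h$ copies of $G$, say $B_1(p),\dots,B_h(p)$. There are therefore $vh/N$ copies. Give each copy $B$ its own space $\mathbb R^D$, orthogonal to the others. In that space, realize the given system as $(u_{B,p})_{p\in B}$, with graph $B$.

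For a Hadamard matrix $H$ of order $h$, define
$$
x_{p,s}=\sum_{i=1}^hH_{si}\,u_{B_i(p),p},\qquad 1\le s\le h.
$$
Then $\langle x_{p,s},x_{p,s'}\rangle=a(HH^T)_{ss'}=ah\,\delta_{ss'}$. For $p\ne p'$, a copy $B$ contributes to $\langle x_{p,s},x_{p',s'}\rangle$ only if $pp'$ is an edge of $B$. There is exactly one such copy, and it contributes $\pm1$.

(c) Let part $p$ consist of all $x\otimes x'$, where $x$ and $x'$ lie in part $p$ of the first and second system. Inner products multiply. They vanish for distinct vectors in one part and equal $\pm1$ across parts.

(d) Let $x_{p,1},\dots,x_{p,m}$ be part $p$ of the first system, and let $y_1,\dots,y_m$ be the second system. Take the vectors $x_{p,s}\oplus(e_p\otimes y_s)$. For any two distinct ones, exactly one of the two summands contributes to the inner product, and it contributes $\pm1$.

(e) Write the given Gram matrix as $aI+S$, and put $r=ta-b$. Then $r$ is odd and $|r|\le t-1$. Since $t$ is even, there is a regular graph of degree $(t-1+r)/2$ on $t$ vertices. Let $C$ have zero diagonal, entry $1$ on its edges and entry $-1$ on its non-edges. Then $C\mathbf 1=r\mathbf 1$ and $\|C\|\le t-1$.

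Choose $w\in\{\pm1\}^t$ with sum zero and put $z=\mathbf 1_N\otimes w$. Consider
$$
\Gamma=\begin{pmatrix} bI+S\otimes J_t+I_N\otimes C & z\mathbf 1_e^T\\ \mathbf 1_ez^T & (b-1)I_e+J_e\end{pmatrix}.
$$
Its diagonal entries equal $b$ and its other entries are $\pm1$.

The subspace $V=(\mathbb R^N\otimes\mathbf 1_t)\oplus0$ is invariant under $\Gamma$. On $V$, the matrix acts as $(b+r)I+tS=t(aI+S)$, which is positive semidefinite with nullity at least $N-D$.

On $V^\perp=(\mathbb R^N\otimes\mathbf 1_t^\perp)\oplus\mathbb R^e$, the term $S\otimes J_t$ vanishes, so both diagonal blocks are at least $(b-t)I$. The off-diagonal block has norm $\sqrt{etN}\le b-t$. Thus $\Gamma$ is positive semidefinite with nullity at least $N-D$, and it is the required Gram matrix. ∎

### C. Proof of Theorem 2

We first record two building blocks. The first is due to Wocjan and Beth (2005). The second is the Steiner construction with some extra coordinates.

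**Lemma 7.** *Fix an integer $v\ge2$. For every sufficiently large Hadamard order $g$, there exist*

*(i) a $v$-partite $(g,vg^2,g^2)$-system;*

*(ii) a complete $(b,vg^2,2g^2)$-system, for each $b\in\{g-1,g+1\}$.*

*Proof.* (i) Use the points in Lemma 3 as coordinates. On each line, place each row of a Hadamard matrix of order $g$, with zeros elsewhere. Each partition gives $g^2$ orthogonal vectors. Vectors from different partitions overlap in exactly one coordinate.

(ii) Normalize a Hadamard matrix of order $g$ to have an all-ones column. Deleting or duplicating this column gives $E\in\{\pm1\}^{g\times b}$ whose distinct rows have inner product $\pm1$.

Choose a prime $q\le g-2$ with $q\sim g$. Take the $2vq$ points on $2v$ vertical lines of $\mathbb F_q^2$. Introduce one coordinate for each of these vertical lines and for each of the $q^2$ non-vertical lines. Assign to each point the $q+1$ coordinates of the lines through it, together with $b-q-1$ new private coordinates. Any two points then share exactly one coordinate.

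For each point, write the rows of $E$ in its $b$ coordinates. This gives a complete system with $2vqg\ge vg^2$ vectors. Its dimension is
$$
q^2+2v+2vq(b-q-1)=(1+o(1))g^2.\qquad∎
$$

*Proof of Theorem 2(a).* Let $G$ be the graph in Theorem 1(a), with $M=\binom nj$ vertices and degree $\Delta=j(n-j)$. By Dirichlet's theorem and Lemma 1, there are infinitely many Hadamard orders $h$ divisible by $4M$.

Put $v=\Delta h+1$. Then $\Delta\mid v-1$, and the edge count $M\Delta/2$ divides $\binom v2=v\Delta h/2$. For large $h$, Lemma 2 and Theorem 1(b) give a $v$-partite $(jh,\,vh,\,vh/\gamma)$-system. Finally,
$$
\frac{vh}{(jh)^2}=\frac{\Delta}{j^2}+\frac1{j^2h}=\gamma-1+\frac1{j^2h}.\qquad∎
$$

*Proof of Theorem 2(b).* Put $L=4K$ and write $b=4m+\sigma$ with $\sigma=\pm1$. By Lemma 4, we have $2m-3=p_1+p_2+p_3$ for odd primes with $p_1/p_2\to L$ and $p_2/p_3\to4L$. The Hadamard orders $g_i=2(p_i+1)$ satisfy
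$$
b=g_1+g_2+g_3+\sigma,\qquad g_1\sim Lg_2,\qquad g_2\sim4Lg_3.
$$
In particular, $b/2<g_1<b$ for large $b$. We build the system in three stages, and each inequality below holds for large $b$.

1. Lemma 7(ii) gives a complete system of squared norm $g_3+\sigma$. It has $32L^2g_3^2\ge g_2^2$ vectors in dimension $2g_3^2$.

2. Use it to fill the $2L^2$-partite system of Lemma 7(i) with $g=g_2$. By Theorem 1(d), the result is complete, with squared norm $g_2+g_3+\sigma$. It has $2L^2g_2^2\ge g_1^2$ vectors in dimension $g_2^2+4L^2g_3^2\le2g_2^2$.

3. Use this system to fill the $L$-partite system of Lemma 7(i) with $g=g_1$. The result is complete, with squared norm $b$. It has $Lg_1^2\ge Kb^2$ vectors in dimension at most $g_1^2+2Lg_2^2\le2b^2$. ∎

*Proof of Theorem 2(c).* Let $\mathcal L$ be the set of points that are limits of $(N/a^2,D/a^2)$ for some choice of complete $(a,N,D)$-systems, as $a\to\infty$ through all odd integers. A diagonal argument shows that $\mathcal L$ is closed.

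Fix a system from part (a) and a number $\eta\in(0,1)$. For large odd $a$, choose an even Hadamard order $g\sim(1-\eta)a/a_0$. Then $b=a-a_0g$ is odd and $b\sim\eta a$.

Theorem 1(c) and Lemma 7(i) give a $v$-partite $(a_0g,\,N_0g^2,\,D_0g^2)$-system with parts of size $hg^2$. The ratio $hg^2/b^2$ stays bounded as $a\to\infty$. So part (b) supplies a complete $(b,hg^2,2b^2)$-system for large $a$. Filling yields a complete $(a,\ N_0g^2,\ D_0g^2+2vb^2)$-system. Therefore
$$
\Big((1-\eta)^2\frac{N_0}{a_0^2},\ \ (1-\eta)^2\frac{D_0}{a_0^2}+2v\eta^2\Big)\in\mathcal L.
$$
Let $\eta\to0$ with the system from (a) fixed, and then let $h\to\infty$. This gives $(\gamma-1,\,1-1/\gamma)\in\mathcal L$ for every rational $\gamma>1$, and hence for every real $\gamma>1$. Take $\gamma=1/(1-c)$. ∎

### D. Proof of Theorem 3

The upper bound is (1.2). For the lower bound, note that $a\to\infty$. By passing to subsequences, we may assume that $d/a^2\to c\in[0,1)$.

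**Case 1: $c>0$.** Apply Theorem 2(c) with a parameter $s<c$. The resulting systems eventually have dimension at most $d$. Letting $s\uparrow c$ gives
$$
\liminf\frac{N_{1/a}(d)-d}{a^2}\ge\frac c{1-c}-c=\frac{c^2}{1-c}.
$$
The right side is the limit of $d^2/\big(a^2(a^2-d)\big)$, as required.

**Case 2: $c=0$.** Fix $s\in(0,1/2)$ and put $\beta=s/(1-s)<1$. Since $(\beta-s)/\beta^2=1-s$, we can fix $\lambda>1$ with
$$
\frac{\lambda^2}{\beta^2}\Big(\frac\beta\lambda-s\Big)>1-2s. \tag{D.1}
$$
Let $k=\lfloor(1-2s)d^2/a^2\rfloor$. Then $k\to\infty$ and $k=o(d)$.

Choose an even integer $t\sim\beta a^2/(\lambda d)$, which is possible because this quantity tends to infinity. Note that $t=o(a)$. Since $a$ is odd, it is not an even multiple of $t$. So there is an odd $a'$ with $|a-ta'|<t$, and
$$
a'\sim \frac at\sim\frac{\lambda d}{\beta a}\to\infty.
$$
Write $d+k=tM+e$ with $0\le e<t$. Then $M\sim d/t\sim\beta a'^2/\lambda$.

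Theorem 2(c) gives a complete $(a',N',D')$-system with $N'\sim\beta a'^2$ and $D'\sim sa'^2$. Eventually $M\le N'$, and we keep $M$ of its vectors. By (D.1), eventually $M-D'\ge k$. Also, eventually
$$
etM\le t(d+k)=\Big(\frac\beta\lambda+o(1)\Big)a^2\le(a-t)^2.
$$
Theorem 1(e) now gives a complete system of squared norm $a$ with $d+k$ vectors in dimension $d+k-(M-D')\le d$. Hence $N_{1/a}(d)-d\ge k$. Since $s$ is arbitrary and $a^2-d\sim a^2$, the theorem follows. ∎

### E. Proof of Theorem 4

The lower bound is (1.1). The assumptions imply $d\to\infty$. By passing to subsequences, we may assume that $N/d$ is bounded or tends to infinity. Write $W=W(d,N)$, and fix a small $\delta>0$, which tends to zero at the end.

**Case 1: $N/d$ is bounded.** Put $k=N-d$, and let $a$ be the largest odd integer at most $(1-\delta)/W$. Then $a^2/d\sim(1-\delta)^2N/k$. Since $N/k$ is bounded away from $1$, the ratio $d/a^2$ stays below a constant less than $1$ when $\delta$ is small. Moreover, $d/a\ge\sqrt{dk/N}\to\infty$. So Theorem 3 applies. We have
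$$
a^2-d\le(1-\delta)^2(W^{-2}-d)=(1-\delta)^2\,\frac{d(d-1)}k.
$$
Thus $N_{1/a}(d)-d\ge(1+o(1))k/(1-\delta)^2$, which eventually exceeds $k$. This gives a complete $(a,N,d)$-system with $1/a\sim W/(1-\delta)$. It serves for both fields.

In the remaining cases $N/d\to\infty$, so $W\sim d^{-1/2}$.

**Case 2: $N/d\to\infty$ and $\mathbb F=\mathbb R$.** Choose a Hadamard order $g\sim(1-\delta)\sqrt d$ and a prime $q\le d/g$ with $q\sim d/g$. Eventually $g\le q$. Use as coordinates the $gq\le d$ points on $g$ vertical lines of $\mathbb F_q^2$. On each non-vertical line, place each row of a Hadamard matrix of order $g$.

This is a $(g,q^2g,d)$-system, and $q^2g\sim d^{3/2}/(1-\delta)$ eventually exceeds $N$. Hence $\mu_{\mathbb R}(d,N)\le1/g\sim W/(1-\delta)$.

**Case 3: $N/d\to\infty$ and $\mathbb F=\mathbb C$.** Let $q$ be the least prime with $q\ge d$. Consider the $q^2\ge N$ vectors
$$
\big(e^{2\pi i(\alpha x^2+\beta x)/q}\big)_{x\in\mathbb F_q},\qquad \alpha,\beta\in\mathbb F_q.
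$$
By the evaluation of quadratic Gauss sums, their pairwise inner products have modulus at most $\sqrt q$ (Wootters and Fields, 1989).

Delete each coordinate independently with probability $q^{-1/3}$. With probability tending to one, the number deleted is $(1+o(1))q^{2/3}$. By Lemma 5, at most $d$ coordinates then remain.

Each new inner product has mean of modulus at most $\sqrt q$. It is a sum of independent terms of modulus at most $1$, with total variance at most $q^{2/3}$. By Bernstein's inequality for the real and imaginary parts, it differs from its mean by more than $q^{2/5}$ with probability $\exp(-\Omega(q^{2/15}))$. A union bound over at most $q^4$ pairs gives
$$
\mu_{\mathbb C}(d,N)\le\frac{\sqrt q+q^{2/5}}{q-2q^{2/3}}\sim d^{-1/2}.\qquad∎
$$

### F. Proof of Theorem 5

Theorem 4 gives a complete $(a,N,N-k)$-system with $a\sim\sqrt{N(N-k)/k}$. Write its Gram matrix as $aI+S$, and let $E$ be a $k$-dimensional subspace of its kernel.

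For any projection $P$ onto $E$ we have $SP=-aP$. Hence
$$
ak=|\operatorname{tr}(SP)|\le\sum_{i,j}|P_{ij}|\le N\|P\|_{\infty\to\infty}.
$$
So $\Pi(k,N)\ge ak/N\sim\sqrt{k(N-k)/N}$, which matches Lemma 6.

The matrix $(J-I-S)/2$ is the adjacency matrix of a graph. Its quadratic form is at least $(a-1)/2$ on unit vectors of $E$. Hence $\Lambda(k,N)\ge(a-1)/2$.

Conversely, let $A$ be an adjacency matrix with $k$-th largest eigenvalue $x>0$, and put $T=2A+I-J$. Since $J$ has rank one, the $k-1$ largest eigenvalues of $T$ are at least $2x+1$. Let $\tau$ be their sum. As $\operatorname{tr}T=0$, the Cauchy–Schwarz inequality gives
$$
N(N-1)=\operatorname{tr}T^2\ge\frac{\tau^2}{k-1}+\frac{\tau^2}{N-k+1}\ge(2x+1)^2\,\frac{(k-1)N}{N-k+1}.
$$
Thus $x\le(\tfrac12+o(1))\sqrt{N(N-k)/k}$. ∎
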